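\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Semilinear structure of traveling vortex pairs]
{Every traveling vortex pair of the two-dimensional Euler equations solves a semilinear elliptic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the traveling waves of the two-dimensional Euler equations on the half-plane whose vorticity is nonnegative, bounded and integrable.
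The theory of such vortex pairs has been developed under the ansatz that the vorticity is a function of the stream function in the moving frame.
We prove that this ansatz is no restriction: every such wave has a single family of nested closed streamlines and solves a semilinear elliptic equation.
In particular, two or more vortices of the same sign cannot travel rigidly along a wall, whatever their shapes, strengths and profiles.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We study the traveling waves of the incompressible Euler equations on the half-plane $H=\{z=(x,y)\in\R^2\ ;\ y>0\}$:
\begin{align}\label{E}
    \begin{cases}
        \partial_t\omega+\psi_y\omega_x-\psi_x\omega_y=0, \qquad & z\in H,\\
        -\Delta\psi=\omega, & z\in H,\\
        \psi=0, & z\in\partial H.
    \end{cases}
\end{align}
The unknowns are the vorticity $\omega$ and the stream function $\psi$, and the velocity $(\psi_y,-\psi_x)$ vanishes at infinity.
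By odd reflection, \eqref{E} also describes the mirror symmetric flows on the whole plane.
For this reason, a solution of the form $\omega(x-Wt,y)$ with $\omega\geq0$ is called a traveling vortex pair.

Vortex pairs have a long history, nearly all of which rests on the ansatz
\begin{align}\label{ansatz}
    -\Delta\psi=f(\psi-Wy)\qquad\text{in }H.
\end{align}
Chaplygin and Lamb found an explicit pair for which $f$ is linear on $[0,\infty)$; see \cite{MvH}.
Norbury \cite{No} and Turkington \cite{Tu} constructed solutions of \eqref{ansatz} by variational methods.
Burton \cite{Bu88} maximized the energy among the rearrangements of a given function, and showed that the maximizers satisfy \eqref{ansatz} with a nondecreasing $f$.
When $f$ is a step function, Pierrehumbert \cite{Pi} computed a family of traveling patches which ends with a patch touching the wall. The existence of such a touching patch was proved by Choi--Jeong--Sim \cite{CJS} and Huang--Tong \cite{HT}.
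For the uniqueness and the stability, we refer to Burton \cite{Bu96}, Burton--Nussenzveig Lopes--Lopes Filho \cite{BLL}, and Abe--Choi \cite{AC}.
Solutions containing several pairs were studied by Abe--Jeong--Yao \cite{AJY}; there the pairs have different speeds and move apart.

The Euler equations themselves give much less than \eqref{ansatz}.
They only say that $\omega$ is constant along each streamline, so that a flow with several eddies may have a different profile $f$ in each of them.
Whether a steady flow obeys one global semilinear equation is therefore a basic question on its structure.
Hamel--Nadirashvili \cite{HN17,HN19} answered it for flows in a strip or in the plane which stay away from stagnation, and Elgindi--Huang--Said--Xie \cite{EHSX} for real analytic flows in bounded simply connected domains.
On the whole plane, G\'omez-Serrano--Park--Shi--Yao \cite{GPSY} proved that smooth stationary solutions with nonnegative compactly supported vorticity are radial; see also Ruiz \cite{Ru} and Fan--Wang--Xie--Zhan \cite{FWXZ}.
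None of these results applies to vortex pairs, which have stagnation points and are neither analytic nor radial.
To our knowledge, it has remained open whether every vortex pair satisfies \eqref{ansatz}, and even whether two patches of the same sign can travel together.

The purpose of this paper is to settle these questions in the Yudovich class.
We show that all the superlevel sets of $\psi-Wy$ are connected.
Hence there is only one eddy, and \eqref{ansatz} holds.
No smoothness, symmetry, smallness or variational property of the wave is assumed.

The proof has two parts.
In the first, we regard $y$ as a time variable and derive a monotonicity formula for the midpoints of the horizontal chords of the streamlines.
This formula is an infinitesimal form of Brock's continuous Steiner symmetrization \cite{Br}, a tool which was brought to steady flows in \cite{GPSY,Ru}.
It shows that the wave is symmetric about a vertical line, but it leaves open the possibility of several vortices stacked on this line.
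The second part excludes such stacks.
We differentiate the stream function along the rotations about a point between two of the vortices, and count the nodal domains of this derivative.
Nodal counts for derivatives of a solution go back to Payne \cite{Pa} and Cabr\'e--Chanillo \cite{CC}, where a given semilinear equation and the stability of the solution are available.
We have neither.
Their role is played by a conservation law which follows directly from the Euler equations, together with the sign of $\psi_x$ on one side of the line of symmetry.

Section \ref{sec:reform} rewrites the problem in the moving frame and derives this conservation law.
Section \ref{sec:main} contains the statements.
We establish the key lemmas in Section \ref{sec:key} and complete the proofs in Section \ref{sec:proof}.

\section{Reformulation of the problem}\label{sec:reform}
For $\omega\in L^1(H)\cap L^\infty(H)$, the stream function is
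\begin{align}\label{psi}
    \psi(z)=\frac1{4\pi}\int_H\log\left(1+\frac{4yy'}{|z-z'|^2}\right)\omega(z')\,dz'.
\end{align}
Its odd extension belongs to $W^{2,p}_{\rm loc}(\R^2)$ for all $p<\infty$, and $\nabla^2\psi\in L^2(\R^2)$.
Moreover, $\nabla\psi$ is uniformly continuous and tends to $0$ at infinity.
For $W\in\R$, we put
\[
    \Psi:=\psi-Wy,\qquad u:=(\Psi_y,-\Psi_x).
\]
Then $\omega(x-Wt,y)$ is a weak solution of \eqref{E} if and only if
\begin{align}\label{steady}
    \div(\omega u)=0\qquad\text{in }\mathcal D'(H).
\end{align}
We draw two consequences of \eqref{steady}.

First, \eqref{steady} says that $\omega\nabla\Psi$ is curl free.
Hence there is a Lipschitz function $B$ with $\nabla B=\omega\nabla\Psi$.
Near a point where $\nabla\Psi\neq0$, we may use $\Psi$ as one of two $C^1$ coordinates, and $B$ does not depend on the other one.
Let $\gamma$ be a compact arc of a level set of $\Psi$ on which $\nabla\Psi\ne0$.
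Covering $\gamma$ by finitely many such charts, we find a Lipschitz function $\beta$ such that
\begin{align}\label{local}
    B=\beta(\Psi),\qquad \omega=\beta'(\Psi)\quad\text{a.e.}
\end{align}
in a neighborhood of $\gamma$.

Second, for $c\in\R$ we introduce the angular derivative of $\Psi$ about the point $(0,c)$:
\[
    V_c:=x\Psi_y-(y-c)\Psi_x.
\]
For a smooth function $\Psi$, we have $\Delta V_c=x\Delta\Psi_y-(y-c)\Delta\Psi_x$, and thus
\begin{align*}
    \div(\Psi_x\nabla\Psi_y-\Psi_y\nabla\Psi_x)&=\partial_y(\Psi_x\Delta\Psi)-\partial_x(\Psi_y\Delta\Psi),\\
    \div(\Psi_x\nabla V_c-V_c\nabla\Psi_x)&=x\left\{\partial_y(\Psi_x\Delta\Psi)-\partial_x(\Psi_y\Delta\Psi)\right\}.
\end{align*}
By mollification, these identities hold in $\mathcal D'$ for every $\Psi\in W^{2,2}_{\rm loc}$.
In our case $\Delta\Psi=-\omega$, so that the expression in braces equals $\div(\omega u)$.
Therefore \eqref{steady} yields the conservation laws
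\begin{align}
    \div(\Psi_x\nabla\Psi_y-\Psi_y\nabla\Psi_x)&=0,\label{cons1}\\
    \div(\Psi_x\nabla V_c-V_c\nabla\Psi_x)&=0.\label{cons2}
\end{align}
Note that they involve no derivative of $\omega$ and no profile $f$.

\begin{df}
We call $(\omega,W)$ a \emph{traveling vortex pair} if $\omega\in L^1(H)\cap L^\infty(H)$ is nonnegative and not identically zero, $W\in\R$, and \eqref{steady} holds.
\end{df}

For such a pair, $\psi>0$ in $H$ and $\Psi$ is superharmonic.

\section{Main results}\label{sec:main}
We denote the level sets, the regular set and the set of exceptional values of $\Psi$ by
\begin{gather*}
    \Gamma_c:=\{z\in H\ ;\ \Psi(z)=c\},\qquad
    \cR:=\{z\in H\ ;\ \nabla\Psi(z)\neq0\},\\
    \cC:=\Psi(H\setminus\cR)\cup\{0\}.
\end{gather*}
The set $\cC$ has measure zero, by the Morse--Sard theorem for functions in $W^{2,p}_{\rm loc}(\R^2)$ with $p>2$; see \cite{DP}.

\begin{thm}\label{thm:1}
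Let $(\omega,W)$ be a traveling vortex pair.
Then $W>0$, the support of $\omega$ is bounded, and the following statements hold.
\begin{enumerate}[{\rm (i)}]
    \item There exists a bounded Borel function $f:\R\to[0,\infty)$, vanishing on $(-\infty,0]$, such that
    \[
        -\Delta\psi=\omega=f(\psi-Wy)\qquad\text{a.e. in }H.
    \]
    \item For every $c<\sup\Psi$, the set $\{\Psi>c\}$ is connected.
    If in addition $c\notin\cC$, then $\Gamma_c$ is a single $C^1$ curve, which is closed for $c>0$ and unbounded for $c<0$.
    \item After a translation in $x$, the function $\Psi$ is even in $x$ and nonincreasing in $|x|$, and every superlevel set of $\Psi(0,\cdot)$ is an interval.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:1}
Let $K_1,\dots,K_N\subset\overline H$ be pairwise disjoint compact sets whose complements in $\R^2$ are connected.
Let $(\omega,W)$ be a traveling vortex pair such that $\omega=0$ outside $K_1\cup\dots\cup K_N$.
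Then $\omega=0$ a.e.\ outside one of these sets, say $K_j$.
If moreover $\omega>0$ a.e.\ on $K_j$, then $K_j=\{\Psi>c_0\}$ up to a null set, for some $c_0\geq0$.
\end{cor}

\begin{rem}
We add some comments on these results.
\begin{enumerate}
    \item
    Corollary \ref{cor:1} excludes every rigidly traveling configuration of two or more simply connected patches of the same sign with disjoint closures.
    It also shows that a single such patch solves the free boundary problem $-\Delta\psi=\kappa\mathbf 1_{\{\psi-Wy>c_0\}}$ of \cite{Tu,Pi,CJS,HT}.
    Since $f$ is not claimed to be monotone or continuous, vortices made of nested layers are allowed by Theorem \ref{thm:1}.
    \item
    The sign condition on $\omega$ cannot be dropped from (ii).
    Let $k$ be the third positive zero of the Bessel function $J_1$, and define in polar coordinates
    \[
        \Psi=-\frac{2WJ_1(kr)}{kJ_0(k)}\sin\theta\quad(r\leq1),\qquad
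        \Psi=-W\left(r-\frac1r\right)\sin\theta\quad(r\geq1).
    \]
    For $W>0$ this is a traveling wave with bounded, compactly supported vorticity, and $\{\Psi>0\}$ has two components.
    \item
    Vortex sheets are outside the class considered here.
\end{enumerate}
\end{rem}

\section{Key estimates}\label{sec:key}
Throughout this section, $(\omega,W)$ is a traveling vortex pair.
The localization argument in the first lemma is taken from the proof of \cite[Theorem 3.4]{Zh}.

\begin{lemm}\label{lemm:supp}
We have $W>0$, and $\omega$ has bounded support.
\end{lemm}
\begin{proof}
For every Lipschitz function $g$ on $\overline H$, it holds that
\begin{align}\label{test}
    \int_H\omega\,u\cdot\nabla g\,dz=0.
\end{align}
Indeed, a cutoff at $|z|\sim R$ produces an error $O(\|\omega\|_{L^1(|z|>R)})$.
For fixed $R$, a cutoff at $y\sim\delta$ produces an error $O(\sup_{y<2\delta}|\psi_x|)$, which tends to $0$ because $\psi_x=0$ on $\partial H$.

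We take $g=x$ and write $\bar z'=(x',-y')$.
By \eqref{psi},
\[
    W\int_H\omega\,dz=\int_H\omega\psi_y\,dz
    =\frac1{2\pi}\iint_{H\times H}\left(\frac{y+y'}{|z-\bar z'|^2}-\frac{y-y'}{|z-z'|^2}\right)\omega(z)\omega(z')\,dz\,dz'.
\]
The second kernel is antisymmetric and the first one is positive, so that $W>0$.
Choose $R$ with $|\nabla\psi|\leq W/2$ for $|z|\geq R$, and let $e=(1,\pm1)/\sqrt2$.
Then $u\cdot e<0$ for $|z|\geq R$.
Taking $g=(z\cdot e-R)_+$ and $g=(-z\cdot e-R)_+$ in \eqref{test}, we see that $\omega=0$ a.e.\ on $\{|z\cdot e|>R\}$ for both choices of $e$.
\end{proof}

The odd extension of $\omega$ has integral zero.
Hence, for large $|z|$,
\begin{align}\label{decay}
    |\nabla^k\psi(z)|\leq C|z|^{-1-k},\qquad k=0,1,2.
\end{align}
In particular, $\Psi_y<0$ outside a bounded set, and $\cC$ is compact.

For $y,t>0$, a \emph{chord} at $(y,t)$ is a connected component $I=(a,b)$ of the bounded open set $\{x\ ;\ \psi(x,y)>t\}$.
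Its endpoints $(a,y)$ and $(b,y)$ lie on $\Gamma_{t-Wy}$.
We write $\mu_I:=(a+b)/2$, and we call $I$ \emph{transversal} if $\psi_x(a,y)>0>\psi_x(b,y)$.
By the implicit function theorem, a transversal chord belongs to a family of transversal chords
\begin{align}\label{family}
    I(y,t)=(a(y,t),b(y,t)),\qquad a,b\in C^1,\qquad a_t>0>b_t,
\end{align}
where $(y,t)$ ranges over a small rectangle.
By the one-dimensional Sard theorem, for each $y$ and a.e.\ $t$ the chords at $(y,t)$ are transversal and finite in number.

\begin{lemm}\label{lemm:level}
The following statements hold.
\begin{enumerate}[{\rm (a)}]
    \item If $c\notin\cC$, then each component of $\Gamma_c$ is either a $C^1$ Jordan curve, inside which $\Psi>c$, or an unbounded $C^1$ curve. There is at most one unbounded component.
    \item For a.e.\ $(y,t)$, every chord $(a,b)$ at $(y,t)$ satisfies $\omega(a,y)=\omega(b,y)$.
\end{enumerate}
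\end{lemm}
\begin{proof}
(a) Since $c\neq0$, the one-dimensional manifold $\Gamma_c$ is closed in $\R^2$.
The inequality inside a Jordan curve follows from the strong minimum principle.
As $\psi$ is bounded, $\Gamma_c$ lies in a horizontal strip, and it meets each vertical line with large $|x|$ at most once because $\Psi_y<0$ there.
Thus $\Gamma_c$ has at most two ends.

(b) Consider a chord with $c:=t-Wy\notin\cC$.
Suppose that one of its endpoints lies on a Jordan curve $\gamma\subset\Gamma_c$.
Near this point, $\{\Psi>c\}$ is the inner side of $\gamma$.
Hence the chord lies inside $\gamma$, and by (a) its other endpoint belongs to $\gamma$.
If neither endpoint lies on a Jordan curve, then both lie on the unique unbounded component.
In either case they are joined by an arc of $\Gamma_c$, so that \eqref{local} holds near both of them with the same $\beta$.

The transversal chords with $t-Wy\notin\cC$ are therefore covered by countably many families \eqref{family} such that \eqref{local} holds, with one function $\beta$, near both ends.
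In such a family, the maps $(y,t)\mapsto(a(y,t),y)$ and $(y,t)\mapsto(b(y,t),y)$ are $C^1$ diffeomorphisms.
Thus $\omega(a,y)=\beta'(t-Wy)=\omega(b,y)$ for a.e.\ $(y,t)$.
\end{proof}

A point $z$ with $\psi_x(z)\ne0$ is an endpoint of exactly one chord, and we denote the midpoint of this chord by $\mu(z)$.
The other endpoint is a semicontinuous function of $z$ on each of the sets $\{\pm\psi_x>0\}$, so that $\mu$ is a Borel function.
The next lemma contains the monotonicity formula.

\begin{lemm}\label{lemm:mono}
Every chord $(a,b)$ with $\psi_x(a,y)>0$ is transversal.
Moreover, $\mu$ is locally constant on the open set $U:=\{z\in H\ ;\ \psi_x(z)>0\}$.
\end{lemm}
\begin{proof}
\emph{Step 1.}
Let $\sigma:=\arctan$.
We put $S:=\sigma(\mu)\psi_x$ where $\psi_x\neq0$, and $S:=0$ elsewhere.
For a bounded Borel function $g$, the one-dimensional area formula gives
\begin{align}\label{area}
    \int_\R S(x,y)g(x)\,dx=\int_0^\infty\sum_{I=(a,b)}\sigma(\mu_I)\,\{g(a)-g(b)\}\,dt,
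\end{align}
where the sum runs over the chords at $(y,t)$.
By Lemma \ref{lemm:level} (b), it follows that
\begin{align}\label{orth}
    \int_\R S\psi\,dx=0,\qquad\int_\R S\Delta\psi\,dx=0\qquad\text{for a.e. }y.
\end{align}

\emph{Step 2.}
Let $k$ be either the Dirac mass $\delta$ or $k_h:=(2h)^{-1}\mathbf 1_{[-h,h]}$, and let $\kappa$ be its odd primitive.
With the convolution taken in $x$, we define
\[
    J_k(y,y'):=\int_\R S(x,y)\,(k*\psi)(x,y')\,dx,\qquad
    P_k(y,y'):=J_k(y,y')+J_k(y',y).
\]
For two intervals $I=(a,b)$ and $I'=(a',b')$ with distinct endpoints, we set
\begin{align*}
    K(I,I'):={}&(k*\mathbf 1_{I'})(a)-(k*\mathbf 1_{I'})(b)\\
    ={}&\kappa(a-a')+\kappa(b-b')-\kappa(a-b')-\kappa(b-a').
\end{align*}
The second expression shows that $K(I',I)=-K(I,I')$.
The first one shows that $(\mu_I-\mu_{I'})K(I,I')\geq0$, because $k*\mathbf 1_{I'}$ is a nonincreasing function of the distance to $\mu_{I'}$.
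We now use \eqref{area} and the layer cake formula $\psi(\cdot,y')=\int_0^\infty\sum_{I'}\mathbf 1_{I'}\,dt'$.
All the integrals converge absolutely, since $\psi$ is bounded and $\psi_x$ is integrable on each line.
We obtain
\begin{align}\label{P}
    P_k(y,y')=\int_0^\infty\!\!\int_0^\infty\sum_{I,I'}\{\sigma(\mu_I)-\sigma(\mu_{I'})\}K(I,I')\,dt\,dt',
\end{align}
where $I$ and $I'$ run over the chords at $(y,t)$ and $(y',t')$, respectively.
Every term in \eqref{P} is nonnegative.

\emph{Step 3.}
We approximate the Laplacian by
\[
    \Delta_h\psi:=h^{-2}\left\{6(k_h*\psi-\psi)+\psi(x,y+h)+\psi(x,y-h)-2\psi\right\}.
\]
Since $\nabla^2\psi\in L^2$, we have $\Delta_h\psi\to\Delta\psi$ in $L^2$ as $h\to+0$.
For $0\leq\zeta\in C_c^\infty(0,\infty)$, we put
\[
    D_h(\zeta):=\frac1{h^2}\int_0^\infty\zeta(y)\left\{3P_{k_h}(y,y)+P_\delta(y,y+h)\right\}dy\geq0.
\]
For small $h$, the first identity of \eqref{orth} and a shift in $y$ give
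\[
    \int_H\zeta S\Delta_h\psi\,dz
    =D_h(\zeta)+\int_H\frac{\zeta(y)-\zeta(y-h)}h\,S\,\frac{\psi(x,y-h)-\psi(x,y)}h\,dz.
\]
Since $S\in L^2(H)$, the left-hand side tends to $0$ by the second identity of \eqref{orth}.
Hence
\begin{align}\label{M}
    \lim_{h\to+0}D_h(\zeta)=\int_0^\infty\zeta'(y)M(y)\,dy,\qquad M(y):=\int_\R S\psi_y\,dx.
\end{align}
Thus $M$ is nonincreasing in the sense of distributions.
On the other hand, $M(y)\to0$ both as $y\to+0$ and as $y\to\infty$, by \eqref{decay} and $\psi_x(x,0)=0$.
Given $\zeta_0$ with $0\leq\zeta_0\leq1$, we apply \eqref{M} to a function $\zeta\geq\zeta_0$ such that $\zeta=1$ on $[\varepsilon,1/\varepsilon]$ and $\|\zeta'\|_{L^1}=2$.
Using $D_h(\zeta_0)\leq D_h(\zeta)$ and letting $\varepsilon\to+0$, we conclude that
\begin{align}\label{D0}
    \lim_{h\to+0}D_h(\zeta)=0\qquad\text{for all }0\leq\zeta\in C_c^\infty(0,\infty).
\end{align}

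\emph{Step 4.}
Consider a family \eqref{family}, and write $a=m-\ell$ and $b=m+\ell$.
In \eqref{P}, we keep only the pairs $I$, $I'$ from this family with $t'=t+h\tau$ and bounded $\tau$, so that $dt'=h\,d\tau$.
For such pairs and small $h$, we have $K(I,I')=\kappa(a-a')+\kappa(b-b')$.

First, let $k=k_h$ and $I'=I(y,t+h\tau)$, where $|\tau|\leq\tau_0$ and $\tau_0$ is small.
Then $K(I,I')=(\mu_I-\mu_{I'})/h$, and
\[
    h^{-1}\{\sigma(\mu_I)-\sigma(\mu_{I'})\}K(I,I')\longrightarrow\sigma'(m)\,m_t^2\,\tau^2.
\]
By \eqref{D0} and Fatou's lemma, $m_t=0$.

Next, let $k=\delta$ and $I'=I(y+h,t+h\tau)$.
Then
\[
    \frac{a'-a}h\longrightarrow m_y-(\ell_y+\tau\ell_t),\qquad
    \frac{b'-b}h\longrightarrow m_y+(\ell_y+\tau\ell_t).
\]
If $m_y\neq0$, then the condition $|\ell_y+\tau\ell_t|<|m_y|$ defines a nonempty open interval of $\tau$, because $\ell_t<0$.
For such $\tau$ and small $h$, we have $K(I,I')=-\sgn m_y$, and hence
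\[
    h^{-1}\{\sigma(\mu_I)-\sigma(\mu_{I'})\}K(I,I')\longrightarrow\sigma'(m)|m_y|>0.
\]
Using \eqref{D0} and Fatou's lemma again, we get $m_y=0$.

Thus $m$ is constant in every family \eqref{family}.
Since $a_t=1/\psi_x(a,y)$ and $b_t=1/\psi_x(b,y)$, every transversal chord satisfies
\begin{align}\label{slope}
    \psi_x(b,y)=-\psi_x(a,y).
\end{align}

\emph{Step 5.}
Let $(a,b)$ be a chord at $(y,t)$ with $\psi_x(a,y)>0$.
Take regular values $t_n\downarrow t$ of $\psi(\cdot,y)$, and let $(a_n,b_n)$ be the chord at $(y,t_n)$ whose left endpoint is close to $a$.
These chords increase to $(a,b)$.
Passing to the limit in \eqref{slope}, we see that $(a,b)$ is transversal.
Step 4 then shows that $\mu$ is constant near $(a,y)$.
\end{proof}

To pass from this local symmetry to a global one, we study the zeros of $\psi_x$.
We use the equation for the direction of the flow, which also plays a central role in \cite{HN19}.

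\begin{lemm}\label{lemm:zero}
The following statements hold.
\begin{enumerate}[{\rm (a)}]
    \item If $z_0\in\cR$ and $\psi_x(z_0)=0$, then $\psi_x$ takes both signs in every neighborhood of $z_0$.
    \item For a.e.\ $y>0$, every $x$ with $(x,y)\in\cR$ and $\psi_x(x,y)=0$ is a strict local extremum point of $\psi(\cdot,y)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $z_0$ be as in (a).
On a small disc around $z_0$, we have $\Psi_y\neq0$, and by \eqref{cons1} the function $q:=\Psi_x/\Psi_y$ solves
\begin{align}\label{q}
    \div(\Psi_y^2\nabla q)=0.
\end{align}
Since $q,\Psi_y\in W^{1,p}$ for all $p<\infty$, it follows that $q\in W^{2,p}_{\rm loc}\subset C^1$, and that $|\Delta q|\leq g|\nabla q|$ with $g\in L^p$.
The similarity principle (see \cite[Chapter III]{Ve}) then gives $q_x-iq_y=e^sF$, where $s$ is continuous and $F$ is holomorphic.
Hence either $q\equiv0$ on the disc, or the critical points of $q$ are isolated.

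We exclude the first case.
By this alternative, the interior $Z$ of $\{z\in\cR\ ;\ \psi_x(z)=0\}$ is relatively closed in $\cR$.
If $Z$ is not empty, then it meets some $\Gamma_c$ with $c\notin\cC$, and therefore it contains a whole component of $\Gamma_c$.
This component has a horizontal tangent everywhere, so that it is a horizontal line on which $\psi$ is constant.
This is impossible, since $\psi$ is positive and tends to $0$ at infinity.

Now (a) follows from the strong maximum principle for \eqref{q}.
Moreover, apart from countably many points, the zero set of $\psi_x$ in $\cR$ is a one-dimensional $C^1$ manifold on which $\nabla q\ne0$.
We apply Sard's theorem to the function $y$ on this manifold.
For a.e.\ $y$, we find that $q_x\neq0$ at all the zeros in $\cR$ of height $y$, and this proves (b).
\end{proof}

\begin{lemm}\label{lemm:sym}
After a translation in $x$, the function $\psi$ is even in $x$ and nonincreasing in $|x|$.
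Moreover, in the quadrant $Q:=\{x>0,\ y>0\}$, we have
\[
    Q\cap\cR=\{z\in Q\ ;\ \psi_x(z)<0\},
\]
and this set is connected and unbounded.
\end{lemm}
\begin{proof}
\emph{Step 1.}
We show that every superlevel set of $\psi(\cdot,y)$ is an interval.
If not, then there are $x_1<x_2<x_3$ and an open interval $Y$ such that
\[
    \Psi(x_2,y)<\min\{\Psi(x_1,y),\Psi(x_3,y)\}\qquad\text{for }y\in Y.
\]
The continuous function $c(y):=\min_{x_1\leq x\leq x_3}\Psi(x,y)$ is not constant on $Y$.
Otherwise $\Psi$ would attain its minimum over $[x_1,x_3]\times Y$ at an interior point, and would be constant on this rectangle.
Hence $c(y)\notin\cC$ on a nonempty open subset of $Y$.
We fix $y$ in this subset such that Lemma \ref{lemm:zero} (b) applies.

Let $a<x_1$ be the left endpoint of the component of $\{\Psi(\cdot,y)\geq c(y)\}$ which contains $[x_1,x_3]$.
It is finite because $c(y)>-Wy$.
We have $(a,y)\in\cR$, and $a$ is neither a strict local maximum point nor a local minimum point of $\psi(\cdot,y)$.
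Therefore $\psi_x(a,y)>0$.
The chord $(a,b)$ which starts from $a$ satisfies $b<x_3$, since $c(y)$ is attained in $(x_1,x_3)$.
By Lemma \ref{lemm:mono}, $\psi_x(b,y)<0$.
This contradicts $\Psi(\cdot,y)\geq c(y)$ on $[b,x_3]$.

\emph{Step 2.}
We show that $U=\{\psi_x>0\}$ is connected.
Consider the open set
\[
    L:=\{(x,y)\in H\ ;\ \psi(x,y)<\psi(x',y)\text{ for some }x'>x\}.
\]
By Step 1, $\psi_x\geq0$ on $L$.
Thus Lemma \ref{lemm:zero} (a) gives $U=L\cap\cR$.
The map $(x,y)\mapsto(y,\Psi(x,y))$ sends $L$ onto the connected open set
\[
    L^*:=\left\{(y,c)\ ;\ y>0,\ -Wy<c<\max_x\Psi(x,y)\right\},
\]
and it maps $U$ homeomorphically onto an open set $U^*\subset L^*$.
The set $U^*$ contains every $(y,c)\in L^*$ with $c\notin\cC$.

We claim that for each $(y_0,c)\in L^*$, there are points $(y,c)\in U^*$ with $y$ arbitrarily close to $y_0$.
Indeed, take a small closed disc in $\{\Psi>c\}$ whose center has height $y_0$, and slide it to the left.
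Since $c>-Wy_0$, it touches $\Gamma_c$ for a first time, at some point $z$.
Clearly $z\in L$, and Hopf's lemma for the superharmonic function $\Psi$ gives $z\in\cR$.
Thus $z\in U$, and the claim follows.

Now let $Y\times Y'\subset L^*$ be an open rectangle.
The segments $Y\times\{c\}$ with $c\in Y'\setminus\cC$ lie in $U^*$ and are dense in the rectangle.
By the claim, for every $c_0\in Y'$ there is a small disc in $U^*$ which meets all these segments with $c$ close to $c_0$.
Since $Y'$ is connected, all the segments lie in one component of $U^*$, and then so does $U^*\cap(Y\times Y')$.
As $U^*$ is dense in the connected set $L^*$, it follows that $U^*$ is connected.

\emph{Step 3.}
By Lemma \ref{lemm:mono} and Step 2, $\mu$ is constant on $U$.
After a translation, $\mu=0$.
Then for each $y$ and a.e.\ $t$, the set $\{\psi(\cdot,y)>t\}$ is empty or an interval centered at $0$.
Hence $\psi$ is even in $x$ and nonincreasing in $|x|$.
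By Lemma \ref{lemm:zero} (a), we have $\psi_x<0$ on $Q\cap\cR$.
This set is thus the mirror image of $U$, and it contains all the points of $Q$ with large $|z|$.
\end{proof}

From now on, we fix the origin as in Lemma \ref{lemm:sym}.
The last lemma replaces the stability assumption which is usual in nodal arguments.

\begin{lemm}\label{lemm:nodal}
Let $c\in\R$, and let $G$ be a bounded component of the open set $\{z\in Q\ ;\ V_c(z)\neq0\}$.
Then $V_c$ does not vanish identically on $\partial G$.
\end{lemm}
\begin{proof}
We write $V:=V_c$ and $v:=-\psi_x$, so that $v\geq0$ on $\overline Q$.
Since $V\neq0$ on $G$, we have $G\subset Q\cap\cR$, and hence $v>0$ on $G$.
By \eqref{cons2}, the field $X:=v\nabla V-V\nabla v\in L^2(G)$ is divergence free.

Suppose that $V=0$ on $\partial G$.
For $\varepsilon>0$, the function $V/(v+\varepsilon)$ belongs to $H^1(G)\cap C(\overline G)$ and vanishes on $\partial G$, so that it belongs to $H^1_0(G)$.
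Therefore
\[
    0=\int_GX\cdot\nabla\frac V{v+\varepsilon}\,dz=\int_G\frac{|X|^2+\varepsilon X\cdot\nabla V}{(v+\varepsilon)^2}\,dz.
\]
By the Schwarz inequality and the dominated convergence theorem,
\[
    \int_G\frac{|X|^2}{(v+\varepsilon)^2}\,dz\leq\int_G\frac{\varepsilon^2}{(v+\varepsilon)^2}|\nabla V|^2\,dz\longrightarrow0\qquad\text{as }\varepsilon\to+0.
\]
Hence $X=0$, and $V/v$ is a nonzero constant on $G$.
In particular, $v=0$ on $\partial G$.
Thus $G$ is both open and closed in $Q\cap\cR$.
This is impossible, since $Q\cap\cR$ is connected and unbounded.
\end{proof}

\section{Proofs of main results}\label{sec:proof}
It remains to exclude stacked vortices and to deduce the semilinear equation.

\begin{proof}[Proof of Theorem \ref{thm:1}]
The assertions on $W$ and on the support are given by Lemma \ref{lemm:supp}.

We first prove (iii).
In view of Lemma \ref{lemm:sym}, it suffices to show that there are no heights $0<y_1<y_2$ such that
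\begin{align}\label{stack}
    \Psi_y(0,y_1)<0<\Psi_y(0,y_2).
\end{align}
Assume \eqref{stack}, and put $c:=(y_1+y_2)/2$.
With $v=-\psi_x\geq0$, we consider on $\overline Q$ the continuous function
\[
    V:=V_c=x\Psi_y+(y-c)v.
\]
It has the following three properties.
\begin{enumerate}[(a)]
    \item We have $V<0$ at the points of $Q$ near $(0,y_1)$, and $V>0$ at the points of $Q$ near $(0,y_2)$.
    Indeed, in each case the first term has the stated sign, and the second term does not have the opposite one.
    \item We have $V<0$ at the points of $Q$ with large $|z|$.
    Indeed, \eqref{decay} gives $v\leq Cx|z|^{-3}$; for $x\geq y$ this follows from the bound for $\nabla\psi$, and for $x\leq y$ from $\psi_x(0,y)=0$ and the bound for $\nabla^2\psi$.
    Hence $V=x(-W+O(|z|^{-2}))$.
    \item We have $V(0,y)=0$ and $V(x,0)=x\Psi_y(x,0)$.
    Here the function $\Psi_y(x,0)=\lim_{y\to+0}\psi(x,y)/y-W$ is nonincreasing in $x\geq0$.
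\end{enumerate}
Let $G_-$ and $G_+$ be the components of $\{z\in Q\ ;\ V(z)\neq0\}$ which contain the points of $Q$ near $(0,y_1)$ and $(0,y_2)$, respectively.

By (b), $G_+$ is bounded.
Lemma \ref{lemm:nodal} then gives a point of $\partial G_+$ at which $V>0$.
This point lies on $\partial Q$, so that by (c) it has the form $(x_*,0)$ with $x_*>0$ and $\Psi_y(x_*,0)>0$.
Using (c) again, we see that $V\geq0$ on $[0,x_*]\times\{0\}$.

The open connected set $G_+$ contains half-discs centered at $(0,y_2)$ and at $(x_*,0)$.
We may thus join these two points by a simple arc which lies in $G_+$ except for its endpoints.
Together with the segments $\{0\}\times[0,y_2]$ and $[0,x_*]\times\{0\}$, this arc bounds a Jordan domain $\mathcal D\subset Q$, and $V\geq0$ on $\partial\mathcal D$.
Since $0<y_1<y_2$, the domain $\mathcal D$ contains the points of $Q$ near $(0,y_1)$.
The connected set $G_-$ does not meet the arc, and hence $G_-\subset\mathcal D$.
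It follows that $G_-$ is bounded and that $V=0$ on $\partial G_-$.
This contradicts Lemma \ref{lemm:nodal}, and (iii) is proved.

Next, we prove (ii).
By (iii), every point of $\{\Psi>c\}$ is joined within this set to the line $x=0$ by a horizontal segment, and the intersection of the set with this line is an interval.
Thus $\{\Psi>c\}$ is connected.
Let $c\notin\cC$ and $c<\sup\Psi$.
If $\Gamma_c$ contains a Jordan curve $\gamma$, then by Lemma \ref{lemm:level} (a) the interior of $\gamma$ is a component of $\{\Psi>c\}$, and so it is the whole of this set.
Every point of $\Gamma_c$ is regular and hence lies in the closure of $\{\Psi>c\}$.
Therefore $\Gamma_c=\gamma$.
If $\Gamma_c$ contains no Jordan curve, then it is a single unbounded curve by Lemma \ref{lemm:level} (a).
Since $\psi$ is positive and tends to $0$ at infinity, the set $\{\Psi>c\}$ is bounded for $c>0$, whereas $\Gamma_c$ meets every vertical line for $c<0$.
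This proves (ii).

Finally, we prove (i).
For $c$ in the open set $\mathcal O:=(-\infty,\sup\Psi)\setminus\cC$, the curve $\Gamma_c$ is connected.
By \eqref{local}, $B$ takes on it a single value $\beta(c)$.
The function $\beta$ is locally Lipschitz on $\mathcal O$, and $\omega=\beta'(\Psi)$ a.e.\ on $\Psi^{-1}(\mathcal O)$.
In particular, $0\leq\beta'\leq\|\omega\|_{L^\infty}$ a.e.
For $c<0$, the curve $\Gamma_c$ leaves the support of $\omega$, so that $\beta'=0$ near $c$.
The rest of $H$ is the preimage under $\Psi$ of a null set.
Thus $\nabla\Psi=0$ a.e.\ on it, and consequently $\omega=-\Delta\Psi=0$ a.e.\ on it.
We obtain (i) by taking for $f$ a bounded nonnegative Borel representative of $\beta'$ on $\mathcal O\cap(0,\infty)$, extended by zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Let $\Sigma$ be the set of all $c\in\mathcal O$ such that $f$ does not vanish a.e.\ on any neighborhood of $c$.
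Then $\Sigma$ is a nonempty subset of $(0,\infty)$, and $\omega=0$ a.e.\ outside $\Psi^{-1}(\Sigma)$.
For $c\in\Sigma$, the Jordan curve $\Gamma_c$ lies in $\supp\omega$, and hence in one of the sets $K_j$.
The complement of $K_j$ is connected and unbounded, so that it does not meet the interior of $\Gamma_c$.
Thus $\{\Psi\geq c\}\subset K_j$.
Since these superlevel sets are nested and nonempty, $j$ does not depend on $c\in\Sigma$.

Put $c_0:=\inf\Sigma$.
Then $\{\Psi>c_0\}\subset K_j$.
Moreover, $\omega=0$ a.e.\ outside $\{\Psi>c_0\}$, because $\Delta\Psi=0$ a.e.\ on the level set $\{\Psi=c_0\}$.
Both assertions follow.
\end{proof}

\end{document}
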